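\documentclass[a4paper,oneside,12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\renewcommand\geq\geqslant
\renewcommand\leq\leqslant
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Af{\mathbb{A}}
\newcommand\Ga{\mathbb{G}_a}
\newcommand\kb{\overline{k}}
\newcommand\Ab{\overline{A}}
\newcommand\Bb{\overline{B}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\wt}{wt}

\numberwithin{equation}{subsection}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem*{The*}{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Def]{Remark}

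\title{Picard group of the forms of the affine plane and of affine spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every separably $\Af^1$-uniruled form of $\Af^2_k$ is a line bundle over a form of $\Af^1_k$. When such a form has a rational point, this gives the exact exponent of its Picard group. It also implies that $\Af^2_k$ is the only $\Af^1$-contractible smooth affine surface over an arbitrary field. Over every imperfect field, we construct a non trivial form of $\Af^2_k$ with the $K$-theory of a point and, for each $d\geq 4$, a non trivial form $Y$ of $\Af^d_k$ such that $Y\times\Af^1_k\cong\Af^{d+1}_k$.
\end{abstract}

{\bf MSC2020 Classification Codes}: 14R10; 14C22; 14G17; 14R25; 14F42.

\tableofcontents

\section*{Introduction and statement of the main results}

Over an imperfect field, the Picard group distinguishes the affine line from each of its non trivial forms having a rational point. In this article we study how far this extends to higher dimension.

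Let $k$ be a field of characteristic $p>0$. A $k$-scheme $Y$ is a \emph{form} of $\Af^d_k$ if $Y_{\kb}\cong\Af^d_{\kb}$, and the form is \emph{trivial} if $Y\cong \Af^d_k$. We write $n(Y)$ for the least $n\geq0$ such that $Y$ becomes trivial over $k_s^{p^{-n}}$. For $d\leq2$ there are no non trivial separable forms \cite{Rus1}, \cite{Kam}, so $k_s$ may be replaced by $k$ in this definition.

Let $X$ be a non trivial form of $\Af^1_k$. R.~Achet proved that $\Pic(X)$ is $p^{n(X)}$-torsion, and that it is non zero if $X(k)\neq\emptyset$ \cite[Th.~2.4]{Ach}. In the latter case the exponent is exactly $p^{n(X)}$, by a result of T.~Kambayashi and M.~Miyanishi \cite[Pro.~4.2.3]{KM}.

For a form $Y$ of $\Af^d_k$, Achet obtained the bound $p^{dn(Y)}$ on the torsion in several cases \cite[Pro.~2.6]{Ach}. The restricted Picard functor of $Y$ is now known to be a smooth unipotent group, by work of Achet and of Z.~Rosengarten (see \cite[Th.~1.6]{Ros}). Non triviality is less well understood. B.~Totaro \cite[Exa.~9.7]{Tot} and D.~Saha \cite[\S3]{Sah} gave non trivial forms of $\Af^2_k$ with a rational point and trivial Picard group, using two $p$-independent elements of $k$. Saha also showed that a form with these two properties has no non trivial $\Ga$-action \cite[Th.~C]{Sah}.

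We replace the group action by an arbitrary separable family of lines. We say that $Y$ is \emph{separably $\Af^1$-uniruled} if there are a smooth connected $k$-variety $T$ and a morphism $T\times\Af^1_k\to Y$ which is smooth at some point and does not factor through $T$. The images of the lines may be singular and may meet each other.

\begin{The*}[\ref{main_th}]
Let $Y$ be a non trivial form of $\Af^d_k$.
\begin{enumerate}[(i)]
\item $\Pic(Y)$ is $p^{n(Y)}$-torsion. For every $e\geq0$, its $p^e$-torsion subgroup is the kernel of $\Pic(Y)\to\Pic(Y_{k^{p^{-e}}})$.
\item Assume that $d=1$, or that $d=2$ and $Y$ is separably $\Af^1$-uniruled. If $Y$ has a zero-cycle of degree prime to $p$ (e.g.\ a rational point), then $\ZZ/p^{n(Y)}\ZZ$ is a non zero direct factor of $\Pic(Y)$.
\end{enumerate}
\end{The*}

Assertion $(i)$ removes the factor $d$ from Achet's bound. It is elementary, and we claim no priority for it. The case $d=1$ of $(ii)$ is a slight extension of \cite[Pro.~4.2.3]{KM}. The substance lies in the case $d=2$, which rests on the following classification.

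\begin{The*}[\ref{th_struct}]
A form of $\Af^2_k$ is separably $\Af^1$-uniruled if and only if it is the total space of a line bundle over a form of $\Af^1_k$.
\end{The*}

The geometric hypotheses of $(ii)$ are needed over \emph{every} imperfect field (Subsection~\ref{pic_triv}). Without uniruledness, there is a non trivial form of $\Af^2_k$ with a rational point which is detected neither by its Picard group nor by its $K$-theory, even after a field extension. Assertion $(ii)$ also fails if the family of lines is allowed to be inseparable, and it fails for separably $\Af^1$-uniruled forms of each dimension $d\geq3$.

It is then natural to ask whether the full $\Af^1$-homotopy type detects non trivial forms. For $d=2$ this is a question of A.~Dubouloz, K.~K.~Madhavan Vijayalakshmi and P.~A.~{\O}stv{\ae}r \cite[Question~4.3.8]{Mad}. We answer it in every dimension except three.

\begin{The*}[\ref{th_contr} and \ref{th_stable}]
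\leavevmode
\begin{enumerate}[(i)]
\item Every $\Af^1$-connected form of $\Af^2_k$ is trivial. Every $\Af^1$-contractible smooth affine surface over $k$ is isomorphic to $\Af^2_k$.
\item If $k$ is imperfect and $d\geq4$, there is a non trivial form $Y$ of $\Af^d_k$ such that $Y\times\Af^1_k\cong\Af^{d+1}_k$. In particular $Y$ is $\Af^1$-contractible.
\end{enumerate}
\end{The*}

In characteristic zero, the characterisation of the plane in $(i)$ is due to U.~Choudhury and B.~Roy \cite{CR}. Positive characteristic is listed as open in \cite{DMO}; see also the discussion in \cite{Mad}. As a consequence, every two-dimensional retract of an affine space is an affine plane (Corollary~\ref{cor_retract}). Cancellation for affine spaces in positive characteristic was disproved by N.~Gupta \cite{Gup1}, \cite{Gup2}, starting from examples of T.~Asanuma \cite{Asa}, and our proof of $(ii)$ follows her method. The new feature is that our varieties become affine spaces over an extension of degree $p$. We do not know whether $\Af^3_k$ has a non trivial $\Af^1$-contractible form.

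Section~\ref{sec_deg} contains the degree estimates which are used in Section~\ref{sec_struct} to prove the classification. Picard groups are treated in Section~\ref{sec_pic}, and contractible forms in Section~\ref{sec_contr}.
\medskip

{\bf Conventions}: The field $k$ has characteristic $p>0$. We fix separable and algebraic closures $k_s\subset\kb$. For a $k$-algebra $A$ we write $A_K=A\otimes_kK$ and $\Ab=A_{\kb}$. The function field of an integral variety $T$ is $\kappa(T)$. The symbol $\langle\dots\rangle$ denotes a span over $\kb$, and the zero polynomial has degree $-\infty$. The terms $\Af^1$-connected and $\Af^1$-contractible refer to the unstable homotopy category of \cite{MV}.

\section{Forms of affine spaces}

\subsection{Forms of the line and rational subspaces}

Let $X$ be a form of $\Af^1_k$ and let $C$ be its regular completion. Then $C\setminus X$ is a single point $P_\infty$, purely inseparable over $k$ \cite[1.1]{Rus1}. This point is rational only if $X$ is trivial \cite[Rem.~1.17]{Ach}.

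\begin{Lem}\label{lem_curve}
Let $X$ be a non trivial form of $\Af^1_k$ and let $L/k$ be a separable extension. Then every $L$-morphism $\Af^1_L\to X_L$ is constant.
\end{Lem}

\begin{proof}
A non constant morphism extends to a $k$-morphism $\mathbb{P}^1_L\to C$. Since $X$ is affine, $\infty$ is sent to $P_\infty$. So the residue field of $P_\infty$ embeds in $L$, and hence equals $k$. This is a contradiction.
\end{proof}

Now let $Y=\Spec A$ be a form of $\Af^2_k$. We call $(x,y)$ a \emph{coordinate system} if $\Ab=\kb[x,y]$. If there is a coordinate system inside $A$, then $A=k[x,y]$ and $Y$ is trivial. A $\kb$-subspace of $\Ab$ is \emph{rational} if it is spanned by elements of $A$.

\begin{Lem}\label{lem_bundle}
Suppose that $\kb[x]$ and $\kb[x]\oplus\kb[x]y$ are rational for some coordinate system $(x,y)$. Then $Y$ is the total space of a line bundle over a form of $\Af^1_k$.
\end{Lem}

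\begin{proof}
Let $B$ and $A_1$ be the intersections of these two subspaces with $A$. Then $\Spec B$ is a form of $\Af^1_k$. By faithfully flat descent, $N=A_1/B$ is an invertible $B$-module. A splitting $N\to A_1$ gives a morphism $\Sym_B(N)\to A$. It is an isomorphism, because it becomes one over $\kb$.
\end{proof}

\subsection{Families of affine lines}\label{sub_fam}

We will use the following consequence of the Jacobian criterion. If $T'\to T\to Y$ are morphisms of smooth $k$-varieties and the composite is smooth at a point, then $T\to Y$ is smooth at the image of that point.

\begin{Lem}\label{lem_bracket}
Let $k=k_s$, and let $Y=\Spec A$ be a smooth connected affine surface which is separably $\Af^1$-uniruled. Then one can choose the dominant morphism $h:T\times\Af^1_k\to Y$, and a $\kb$-derivation $D$ of the field $M=\kappa(T)\otimes_k\kb$, such that the bracket
\begin{equation}\label{eq_bracket}
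\{f,g\}=(\tau\partial_\tau f)(Dg)-(\tau\partial_\tau g)(Df)
\end{equation}
is not identically zero on $\Ab\subset M[\tau]$. Here $\tau$ is the coordinate of $\Af^1_k$, and $D\tau=0$.
\end{Lem}

\begin{proof}
Take $h$ as in the definition. Then $A\subset\mathcal{O}(T)[\tau]$ and $A\not\subset\mathcal{O}(T)$. If $A\subset\mathcal{O}(T)[\tau^p]$, we take $\tau^p$ as a new coordinate. By the remark above, the new morphism is still smooth at some point. After finitely many such steps, $\partial_\tau$ is non zero on $A$.

The $\kb$-derivations of $M(\tau)$ are spanned by $\partial_\tau$ and the derivations of $M$. Since $h$ is generically smooth, their restrictions to $\Ab$ span a space of dimension two over $M(\tau)$. It suffices to choose $D$ whose restriction is independent of that of $\partial_\tau$.
\end{proof}

\section{Degree along a family of lines}\label{sec_deg}

In this Section, $M$ is a field containing $\kb$, $D$ is a $\kb$-derivation of $M$, and $M(\tau)$ carries the bracket \eqref{eq_bracket}. We write $\deg$ for the degree in $\tau$. The valuation $v=-\deg$ has residue field $M$. Neither $\tau\partial_\tau$ nor $D$ increases degrees, so
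\[
v(\{f,g\})\geq v(f)+v(g)\qquad\text{for } f,g\in M(\tau).
\]
Our aim is Proposition~\ref{pro_para}, a version of the inequality of I.~Shestakov and U.~Umirbaev \cite{SU} (see also \cite{Ven}). The original inequality requires characteristic zero. S.~Kuroda has recently obtained an inequality of this type in positive characteristic \cite{Kur}. We give a direct proof of the version we need.

\subsection{A local estimate}

The next lemma is a form of inversion of adjunction on a smooth surface, and it is proved in the usual way, by blowing up.

\begin{Lem}\label{lem_local}
Let $z,w\in M(\tau)$ satisfy $v(z)>0$, $v(w)>0$ and $\{z,w\}\neq0$. Put $a=v(\{z,w\})$. Let $G\in\kb[Z,W]$ be such that $G(0,W)$ is non zero and vanishes to order $\mu$ at $W=0$. Then
\[
v(G(z,w))\leq\mu\,(a-v(z)).
\]
\end{Lem}

\begin{proof}
We have $a\geq v(z)+v(w)>0$, and we argue by induction on $a$. Let $G_m$ be the lowest non zero homogeneous part of $G$. Its degree $m$ is at most $\mu$.

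Suppose first that $v(w)\geq v(z)$, and let $c\in M$ be the residue of $w/z$. If $c\notin\kb$, then $G_m(1,c)\neq0$, so
\[
v(G(z,w))=m\,v(z)\leq\mu\, v(w)\leq\mu(a-v(z)).
\]
If $c\in\kb$, put $w_1=w/z-c$. Then $v(w_1)>0$ and $v(\{z,w_1\})=a-v(z)$; in particular $a-2v(z)>0$. Write $G(Z,Z(W+c))=Z^mG'(Z,W)$. The polynomial $G'(0,W)=G_m(1,W+c)$ is non zero of degree at most $m$. By induction,
\[
v(G(z,w))\leq m\,v(z)+m(a-2v(z))\leq\mu(a-v(z)).
\]

Suppose now that $v(w)<v(z)$, and put $z_1=z/w$. Then $v(\{z_1,w\})=a-v(w)$, so that $v(\{z_1,w\})-v(z_1)=a-v(z)$. Write $G(ZW,W)=W^mG'(Z,W)$. Then $G'(0,W)$ vanishes to order $\mu-m$. By induction,
\[
v(G(z,w))\leq m\,v(w)+(\mu-m)(a-v(z))\leq\mu(a-v(z)).\qedhere
\]
\end{proof}

\subsection{A lower bound for the degree}\label{sub_para}

Let $x,y\in M[\tau]$ be algebraically independent over $\kb$, with $\{x,y\}\neq0$. Since $\tau$ divides $\{x,y\}$, we have $\deg\{x,y\}\geq1$. For non zero $f,g\in\kb[x,y]$, let $\Jac(f,g)$ be the Jacobian determinant with respect to $(x,y)$. Then $\{f,g\}=\Jac(f,g)\{x,y\}$, hence
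\begin{equation}\label{eq_jac}
\deg\Jac(f,g)<\deg f+\deg g.
\end{equation}

Assume that $\deg x=ie$ and $\deg y=je$, where $i,j,e$ are positive integers and $i,j$ are coprime. We give $x$ the weight $i$ and $y$ the weight $j$. For a non zero $g\in\kb[x,y]$, let $\wt g$ be its weight and $g^+$ its part of highest weight. Clearly $\deg g\leq e\wt g$. Let $c\in M^*$ be the residue of $y^i/x^j$.

\begin{Pro}\label{pro_para}
Let $g\in\kb[x,y]$ be non zero.
\begin{enumerate}[(i)]
\item If $c\notin\kb$, then $\deg g=e\wt g$.
\item If $c=1$, write $g^+=(y^i-x^j)^\mu h$ with $h$ prime to $y^i-x^j$. Then
\begin{equation}\label{eq_para}
\deg g\geq e\wt h+\mu\bigl((ij-i-j)e+1\bigr).
\end{equation}
In particular, $\deg g=e\wt g$ when $\mu=0$.
\end{enumerate}
\end{Pro}

\begin{proof}
Put $u=y^i/x^j$. Then $g^+$ is a monomial times a polynomial in $u$ with coefficients in $\kb$. This gives $(i)$.

For $(ii)$, choose a Laurent monomial $z$ in $x,y$ of weight $-1$, so that $v(z)=e$. Then $(z,u)$ is a basis of the group of Laurent monomials. For $r$ large enough we can therefore write
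\[
g=z^{-\wt g}\,u^{-r}\,G(z,u-1),\qquad G\in\kb[Z,W],
\]
and $G(0,W)$ vanishes to order $\mu$ at $0$. Moreover $\{z,u\}=\pm zu\{x,y\}/(xy)$, so
\[
v(\{z,u-1\})-v(z)\leq(i+j)e-1.
\]
Lemma~\ref{lem_local} gives $\deg g\geq e\wt g-\mu((i+j)e-1)$. As $\wt g=\wt h+\mu ij$, this is \eqref{eq_para}.
\end{proof}

\subsection{Weierstrass polynomials}

The bound \eqref{eq_para} is weakest for $i=2$, and we need two complements in that case. We keep the above notation and assume that $i=2$, that $j\geq3$ is odd, and that $c=1$. We call $b\in\kb[x,y]$ a \emph{Weierstrass polynomial} if $b^+=y^2-x^j$. This means that
\[
b=y^2+\alpha(x)y-\gamma(x),
\]
where $\gamma$ is monic of degree $j$ in $x$, and $\alpha$ has degree less than $j/2$ in $x$.

\begin{Lem}\label{lem_small}
Let $b$ be a Weierstrass polynomial.
\begin{enumerate}[(i)]
\item If $p=2$ and $\deg b\leq je$, then $\alpha$ is not constant.
\item If $p=j=3$, $\alpha=0$ and $\deg b\leq2e$, then the coefficient of $x^2$ in $\gamma$ is non zero.
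\end{enumerate}
\end{Lem}

\begin{proof}
$(i)$ Since $\{x,y\}\neq0$, there is $\Delta\in\{\tau\partial_\tau,D\}$ with $\Delta x\neq0$. If $\alpha$ is constant, then $\gamma'(x)\Delta x=\alpha\Delta y-\Delta b$ in $M[\tau]$. The left side has degree at least $2(j-1)e>je$, and the right side has degree at most $je$. This is impossible.

$(ii)$ Choose $\Delta\in\{\tau\partial_\tau,D\}$ with $\Delta y\neq0$. If the coefficient vanishes, then $\gamma'$ is constant and $2y\Delta y=\Delta b+\gamma'\Delta x$. The left side has degree at least $3e$, and the right side has degree at most $2e$. This is again impossible.
\end{proof}

\begin{Lem}\label{lem_square}
Assume that $j=3$ and that $\deg b>2e$ for every Weierstrass polynomial $b$. If $g^+=(y^2-x^3)^2$, then $\deg g>3e$.
\end{Lem}

\begin{proof}
Suppose that $\deg g\leq3e$. Choose a Weierstrass polynomial $b$ with $\beta=\deg b$ minimal. Then $2e<\beta<6e$. As $g$ is monic of degree $4$ in $y$, we can write
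\[
g=b^2+g_1b+g_0,
\]
with $g_0,g_1$ of degree at most $1$ in $y$. The leading terms of $x$ and $y$ in $M[\tau]$ are $\nu^2$ and $\nu^3$, where $\nu$ is the leading term of $y/x$. If $g_l\neq0$, then $g_l^+$ is a scalar multiple of a monomial, so the leading term of $g_l$ lies in $\kb^*\nu^{\wt g_l}$. Since $\deg g<2\beta$, the terms of highest degree in $b^2$, $g_1b$, $g_0$ must cancel.

Suppose that $\beta=le$ with $l\in\{3,4,5\}$, and write the leading term of $b$ as $\theta\nu^l$ with $\theta\in M$. The cancellation is a non trivial polynomial equation for $\theta$ over $\kb$, so $\theta\in\kb$. Subtracting $\theta y$, $\theta x^2$ or $\theta xy$ from $b$ then contradicts the minimality of $\beta$.

So $\beta\notin e\ZZ$. If $g_1\neq0$, then $\deg(g_1b)$ differs both from $2\beta$ and from $\deg g_0$. The cancellation therefore forces
\[
\deg g_0=2\beta,\qquad\deg g_1<\beta.
\]
The integer $\wt g_0=2\beta/e$ is odd, so $g_0^+=\lambda x^ry$ with $\lambda\in\kb^*$.

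If $p\neq2$, consider
\[
\Jac(x,g)=(2b+g_1)\partial_yb+b\,\partial_yg_1+\partial_yg_0.
\]
The first term has degree $\beta+3e$. The other two have degree at most $2\beta-3e<\beta+3e$. By \eqref{eq_jac} we get $\beta+3e<5e$, contradicting $\beta>2e$.

If $p=2$, consider
\[
\Jac(b,g)=b\Jac(b,g_1)+\Jac(b,g_0).
\]
The operator $\Jac(b,\cdot)$ raises weights by at most $1$, so the first term has degree less than $2\beta+e$. On the other hand $\Jac(b,g_0)^+=\lambda x^{r+2}$, so the second term has degree $2\beta+e$. By \eqref{eq_jac} we get $2\beta+e<\beta+3e$, which again contradicts $\beta>2e$.
\end{proof}

\section{Structure of the uniruled forms of the affine plane}\label{sec_struct}

\begin{The}\label{th_struct}
A form $Y$ of $\Af^2_k$ is separably $\Af^1$-uniruled if and only if it is the total space of a line bundle over a form of $\Af^1_k$.
\end{The}

Such a total space has an open subset $T\times\Af^1_k$, so it is separably $\Af^1$-uniruled. The rest of this Section proves the converse. Write $Y=\Spec A$.

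\subsection{The case of a separably closed field}

Assume that $k=k_s$, and embed $\Ab$ in $M[\tau]$ as in Lemma~\ref{lem_bracket}. This embedding comes from $A\subset\kappa(T)[\tau]$ by extension of scalars. Hence each subspace
\[
V_n=\{g\in\Ab\mid\deg g\leq n\}
\]
is rational. We will compute $V_n$ for small $n$ and find coordinates in it.

Choose a coordinate system $(x,y)$ with $\deg x+\deg y$ minimal and $\deg x\leq\deg y$. Then $\{x,y\}\neq0$, so $\deg y>0$. If $\deg x=0$, then $V_0=\kb[x]$ and $V_{\deg y}=\kb[x]\oplus\kb[x]y$, and Lemma~\ref{lem_bundle} applies. It remains to prove the following.

\begin{Pro}
If $\deg x>0$, then $Y\cong\Af^2_k$.
\end{Pro}

\begin{proof}
We use the notation $i,j,e,c,\mu,h$ of Subsection~\ref{sub_para}. Let $E_n$ be the span of the monomials of weight at most $n$.

\emph{Step 1: if $V_{ie}=E_i$ and $V_{je}=E_j$, then $Y$ is trivial.}
If $i=j=1$, then $\langle1,x,y\rangle$ is rational, so it contains a coordinate system lying in $A$. If $i<j$, then $E_i=\langle1,x\rangle$ contains a non constant element of $A$, and $E_j$ contains an element of $A$ of the form $\lambda y+q(x)$ with $\lambda\in\kb^*$. These two elements form a coordinate system.

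\emph{Step 2: reduction to $i=2$.}
If $c\notin\kb$, Step 1 applies by Proposition~\ref{pro_para}~$(i)$. Otherwise we rescale $y$ so that $c=1$. Then $i\neq1$, since replacing $y$ by $y-x^j$ would lower its degree. So $2\leq i<j$. If $i\geq3$, then $ij-i-j\geq j$. By \eqref{eq_para}, every non zero element of $V_{je}$ then has $\mu=0$, and Step 1 applies again.

From now on $i=2$, and \eqref{eq_para} reads
\begin{equation}\label{eq_two}
\deg g\geq\bigl(\wt h+\mu(j-2)\bigr)e+\mu.
\end{equation}
No monomial has weight $1$. So if $g\in V_{je}$ has $\mu\geq1$, then $h$ is constant, and either $\mu=1$, or $\mu=2$ and $j=3$. If moreover $g\in V_{2e}$, then $\mu=1$ and $j=3$. Note also that a non zero difference of two Weierstrass polynomials has $\mu=0$.

\emph{Step 3: the case where $V_{2e}$ contains no Weierstrass polynomial.}
Here $V_{2e}=\langle1,x\rangle$, so $\langle 1,x\rangle=\langle1,x_0\rangle$ for some $x_0\in A$. By Lemma~\ref{lem_square}, no element of $V_{je}$ has $\mu=2$. In view of Step 1, we may thus assume that
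\[
V_{je}=E_j\oplus\kb\, b
\]
for a Weierstrass polynomial $b=y^2+\alpha(x)y-\gamma(x)$.

The subspace $E'=E_j\cap\kb[x]$ is spanned by powers of $x_0$, so it is rational. Choose $a_1,a_2\in A\cap V_{je}$ giving a basis of $V_{je}/E'$. After exchanging them if necessary, we have
\[
y=\lambda y_1+q(x),\qquad y_1=a_1+sa_2,
\]
with $\lambda\in\kb^*$, $s\in\kb$ and $q\in E'$. Then $(x_0,y_1)$ is a coordinate system, and it suffices to show that $s\in k$.

Modulo $E'$, the element $b$ is a linear combination of $y_1$ and $a_2$ in which $a_2$ does occur. Substituting this in the definition of $b$, we get $P(x_0,a_1,a_2)=0$, where
\[
P=(T_1+sT_2)^2+\alpha_1(T_0)(T_1+sT_2)+\gamma_1(T_0)-\lambda_1T_2,\qquad\lambda_1\in\kb^*.
\]
Here $\alpha_1(x_0)$ differs from $(2q(x)+\alpha(x))/\lambda$ by a constant. If $p=2$, then $\alpha_1$ is not constant, by Lemma~\ref{lem_small}~$(i)$.

In the variables $T_0$, $T_1+sT_2$, $T_2$, the polynomial $P$ is linear in the last one with constant coefficient $-\lambda_1$. So it is irreducible, and it generates the kernel of the surjection $\kb[T_0,T_1,T_2]\to\Ab$ given by $(x_0,a_1,a_2)$. This kernel is defined over $k$. Hence so is the line $\kb P$, which is spanned by its non zero elements of least total degree. The coefficient of $T_1^2$ is $1$, so $P$ has coefficients in $k$. The coefficients of $T_1T_2$, $T_1$ and $T_2$ give
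\[
2s\in k,\qquad\alpha_1\in k[T_0],\qquad s\alpha_1-\lambda_1\in k[T_0].
\]
If $p\neq2$, the first relation gives $s\in k$. If $p=2$, the last two do.

\emph{Step 4: the case where $V_{2e}$ contains a Weierstrass polynomial $b=y^2+\alpha(x)y-\gamma(x)$.}
Here $j=3$ and $V_{2e}=\langle1,x,b\rangle$. If $p\neq2$, we replace $y$ by $y+\alpha(x)/2$, which has the same leading term, and so assume that $\alpha=0$.

Write $V_{2e}=\langle1,x_1,x_2\rangle$ with $x_1,x_2\in A$, and let $B$ be the polynomial ring $k[x_1,x_2]$. Then $\Bb=\kb[x,b]$ and $\Ab=\Bb\oplus\Bb y$. By descent, $A/B$ is an invertible $B$-module, so it is free. Thus $A=B\oplus Bw$, where
\[
w=y_1+g,\qquad y_1=\lambda y,\qquad\lambda\in\kb^*,\quad g\in\Bb.
\]
The trace and the norm of $w$ lie in $B$.

Suppose that $p\neq2$. The trace of $w$ is $2g$, so $g\in B$ and $y_1\in A$. Hence
\[
y_1^2=\lambda^2(\gamma(x)+b)\in A\cap\Bb=B.
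\]
Let $\ell\neq0$ be the linear part of $x$ as a polynomial in $x_1,x_2$. The cubic part of $y_1^2$ is $\lambda^2\ell^3$. If $p=3$, its quadratic part is a non zero multiple of $\ell^2$, by Lemma~\ref{lem_small}~$(ii)$. In all cases a non zero multiple of $\ell^m$ lies in $B$, for some $m$ prime to $p$. After exchanging $x_1$ and $x_2$ if necessary, $\ell$ is proportional to some $x_1+sx_2$. Comparing the coefficients of $x_1^m$ and $x_1^{m-1}x_2$ gives $ms\in k$. So $(x_1+sx_2,y_1)$ is a coordinate system in $A$.

Suppose that $p=2$. The trace of $w$ is $\lambda\alpha(x)$, which has degree exactly one in $x$ by Lemma~\ref{lem_small}~$(i)$. We may therefore take $x_1=\lambda\alpha(x)$. The norm of $w$ is then
\[
w^2+x_1w=\gamma_1(x_1)+\lambda_1x_2+g^2+x_1g,
\]
with $\gamma_1\in\kb[x_1]$ and $\lambda_1\in\kb$. Write $g=\sum_ng_n(x_1)x_2^n$. The coefficients of $x_2$ and of $x_2^n$ for $n\geq2$ give
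\[
\lambda_1+x_1g_1\in k[x_1],\qquad x_1g_n+g_{n/2}^2\in k[x_1],
\]
where $g_{n/2}=0$ for $n$ odd. By induction, $g_n\in k[x_1]$ for all $n\geq1$. So $(x_1,y_1+g_0(x_1))$ is a coordinate system in $A$.
\end{proof}

\subsection{Descent to the base field}

\begin{proof}[End of the proof of Theorem \ref{th_struct}]
Let $k$ be arbitrary. The surface $Y_{k_s}$ is separably $\Af^1$-uniruled, as one sees by taking a connected component of $T_{k_s}$. So $A_{k_s}=\Sym_B(N)$, where $\Spec B$ is a form of $\Af^1_{k_s}$ and $N$ is an invertible $B$-module. If this form is trivial, then $Y_{k_s}\cong\Af^2_{k_s}$. In that case $Y\cong\Af^2_k$, because separable forms of the plane are trivial \cite[Th.~3]{Kam}.

Otherwise, $B$ is the set of functions which are constant along every morphism $\Af^1_{k_s}\to Y_{k_s}$. Indeed, elements of $B$ have this property by Lemma~\ref{lem_curve}, and the converse holds because the rational points of $\Spec B$ are dense. So $B$ is stable under the Galois group of $k_s/k$. This group then acts on the generic fibre of $Y_{k_s}\to\Spec B$, which is an affine line. It therefore preserves the set $B\oplus N$ of functions of degree at most one on that fibre. By Galois descent, $B$ and $B\oplus N$ are spanned by elements of $A$, and Lemma~\ref{lem_bundle} applies.
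\end{proof}

\begin{Rem}
Let $Y$ be the total space of a line bundle over a non trivial form $X$ of $\Af^1_k$. The above proof shows that the projection $Y\to X$ is determined by $Y$. The line bundle is then determined too, as the restriction of the relative tangent bundle to any section. So $Y$ is a product of a curve and $\Af^1_k$ only when the bundle is trivial. In particular, the product decomposition stated in \cite[Th.~A]{Sah} for forms with a $\Ga$-action has to be replaced by a line bundle. This does not affect the statement of \cite[Th.~C]{Sah}.
\end{Rem}

\section{Picard group of the forms of affine spaces}\label{sec_pic}

\subsection{Proof of the main theorem}

\begin{The}\label{main_th}
Let $Y$ be a non trivial form of $\Af^d_k$.
\begin{enumerate}[(i)]
\item $\Pic(Y)$ is $p^{n(Y)}$-torsion. For every $e\geq0$, its $p^e$-torsion subgroup is the kernel of $\Pic(Y)\to\Pic(Y_{k^{p^{-e}}})$.
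\item Assume that $d=1$, or that $d=2$ and $Y$ is separably $\Af^1$-uniruled. If $Y$ has a zero-cycle of degree prime to $p$, then $\ZZ/p^{n(Y)}\ZZ$ is a non zero direct factor of $\Pic(Y)$.
\end{enumerate}
\end{The}

\begin{proof}
$(i)$ Write $Y=\Spec A$, and represent a class of $\Pic(Y)$ by an invertible ideal $I\subset A$. Then $I\Ab=g\Ab$, where $g$ is unique up to a scalar. Choose a $k$-basis $(a_l)$ of $A$, and normalise $g=\sum\lambda_la_l$ so that one of the $\lambda_l$ equals $1$. For $k\subset K\subset\kb$, the ideal $IA_K$ is principal if and only if a non zero scalar multiple of $g$ lies in $A_K$. This holds if and only if all the $\lambda_l$ lie in $K$.

The elements $a_l^{p^e}$ are linearly independent, because $\Ab$ is reduced. We apply the same criterion to $I^{p^e}$ and $g^{p^e}=\sum\lambda_l^{p^e}a_l^{p^e}$. It shows that $I^{p^e}$ is principal if and only if all the $\lambda_l$ lie in $k^{p^{-e}}$. This proves the second assertion.

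The $\lambda_l$ are fixed by ${\rm Aut}(\kb/k)$, so they are purely inseparable over $k$. They also lie in $k_s^{p^{-n(Y)}}$, since $Y$ is an affine space over this field. Hence they lie in $k^{p^{-n(Y)}}$, which proves the first assertion.

$(ii)$ Let $X$ be a non trivial form of $\Af^1_k$ with a divisor $Z$ of degree prime to $p$. Let $p^e$ be the order of $Z$ in $\Pic(X)$, and put $K=k^{p^{-e}}$. By $(i)$, the divisor $Z_K$ is principal. Principal divisors on the regular completion of $X_K$ have degree zero, so the degree of its point at infinity divides $\deg Z$. That degree is a power of $p$, hence equals $1$. So $X_K$ is trivial and $e\geq n(X)$. By $(i)$ and Lemma~\ref{lem_curve}, $e=n(X)\geq1$. The subgroup generated by $Z$ is a direct factor, because $\ZZ/p^e\ZZ$ is injective as a module over itself. This settles the case $d=1$.

If $d=2$, then by Theorem~\ref{th_struct} the surface $Y$ is a line bundle over a form $X$ of $\Af^1_k$. So $\Pic(Y)\cong\Pic(X)$. Every field which trivialises $X$ trivialises $Y$. Hence $X$ is non trivial and $n(Y)\leq n(X)$. The given zero-cycle pushes forward to a divisor of degree prime to $p$ on $X$. So $\ZZ/p^{n(X)}\ZZ$ is a direct factor of $\Pic(Y)$, and $(i)$ gives $n(X)=n(Y)$.
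\end{proof}

\subsection{Examples of forms with trivial Picard group}\label{pic_triv}

In this Subsection $k$ is any imperfect field. We fix $t\in k\setminus k^p$, and put $s=t^{1/p}$ and $K=k(s)$. If $L$ is an extension of $k$ with $t\notin L^p$, then comparing leading coefficients gives
\begin{equation}\label{eq_aniso}
\deg(tf^p+g^p)=p\max(\deg f,\deg g)\qquad\text{for }f,g\in L[\tau].
\end{equation}
We will use affine modifications in the sense of \cite{KZ}, through the following standard fact.

\begin{Lem}\label{lem_modif}
Let $E$ be a domain, let $x\in E$ be non zero, and let $m\geq1$. Let $h\in E[U]$ be congruent to $U$ modulo $x$. Then $E[U][h/x^m]$ is a polynomial ring in one variable over $E$.
\end{Lem}

\begin{proof}
Iterating $c\mapsto c-h(c)$ from $c=0$, we find $c\in E$ with $h(c)\in x^mE$. Write $h=h(c)+(U-c)q$. Then $q\equiv1$ modulo $x$, so $q$ is invertible modulo $x^m$. Hence the ideals $(x^m,h)$ and $(x^m,U-c)$ coincide, and $E[U][h/x^m]=E[(U-c)/x^m]$.
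\end{proof}

In $R=k[z,w]$, consider the polynomials
\[
f=w+tw^p+z^p,\qquad\pi=f^p-t,\qquad u=z+fw.
\]
Let $S\subset\Af^3_k=\Spec R[y]$ be the surface of equation $\pi y=u$. It contains the origin.

\begin{The}\label{th_surface}
The surface $S$ is a form of $\Af^2_k$, and every morphism $\Af^1_k\to S$ is constant. For every field extension $L/k$, we have $\Pic(S_L)=0$, and $K_n(L)\to K_n(S_L)$ is an isomorphism for all $n\geq0$.
\end{The}

\begin{proof}
Over $K$, put $u_0=z+sw$ and $x=f-s$. Since $f=w+u_0^p$, we have $R_K=K[x,u_0]$. Moreover $\pi=x^p$ and $u=u_0+xw$. Identifying $k[f]/(\pi)$ with $K$ by $f\mapsto s$, we get
\[
R/(\pi)\cong R_K/(x)=K[u].
\]
So $\pi$ is prime in $R$ and does not divide $u$. Therefore $A=\mathcal{O}(S)$ equals $R[u/\pi]$. By Lemma~\ref{lem_modif} with $E=K[x]$, we have $S_K\cong\Af^2_K$.

Consider $z,w,y\in k[\tau]$ with $\pi y=u$, and put $r=\max(\deg z,\deg w)$. Suppose that $r>0$. By \eqref{eq_aniso}, $\deg f=pr$. So $\deg\pi=p^2r>(p+1)r\geq\deg u$, which forces $u=0$, that is $z=-fw$. As $\deg f>r$, this gives $z=w=0$, a contradiction. So $z$ and $w$ are constant. Then $\pi$ is a non zero constant, and $y$ is constant as well.

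If $t\in L^p$, then $S_L\cong\Af^2_L$. Otherwise $S_L$ is given by the same construction over $L$. So for the last assertions we may assume that $L=k$. We have
\[
A[1/\pi]=R[1/\pi],\qquad A/(\pi)=K[y].
\]
Thus $\pi$ is prime in $A$, and $A$ is factorial by Nagata's criterion.

The rings $R$, $A$, $R/(\pi)$ and $A/(\pi)$ are regular, and $\pi$ is a non zero divisor in $R$ and in $A$. So $R\to A$ induces a morphism between the localisation sequences in $K$-theory associated with $\pi$ \cite{Qui}. The map $R/(\pi)\to A/(\pi)$ is a morphism of $K$-algebras $K[u]\to K[y]$. It induces isomorphisms in $K$-theory, by homotopy invariance. The five lemma then gives $K_n(A)\cong K_n(R)\cong K_n(k)$.
\end{proof}

\begin{Cor}
For every $d\geq3$, the variety $S\times\Af^{d-2}_k$ is a non trivial form of $\Af^d_k$. It is separably $\Af^1$-uniruled, has a rational point, and has trivial Picard group.
\end{Cor}

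\begin{proof}
Only the non triviality needs a proof. Since $k$ is infinite and every morphism $\Af^1_k\to S$ is constant, every morphism $\Af^d_k\to S$ is constant.
\end{proof}

We now show that separability is needed in Theorem~\ref{main_th}. In $k[a,b,c]$, put
\[
H=b-ta^p,\qquad F=a+b^pH-c^p=a+b^{p+1}-t(ab)^p-c^p.
\]
These polynomials have two properties, which will be used again in Section~\ref{sec_contr}. First, over $K$,
\begin{equation}\label{eq_geom}
F=a+b^{p+1}-c_1^p,\qquad\text{where }c_1=c+sab.
\end{equation}
Second, let $\eta$ be a new variable, and put $h=H-\eta^p$, $\xi=c-b\eta$ and $a_1=a-\xi^p$. Then, over $k$,
\begin{equation}\label{eq_cover}
k[a,b,c,\eta]=k[a_1,h,\xi,\eta],\qquad F=a_1+b^ph.
\end{equation}
Indeed $a=a_1+\xi^p$, $b=h+ta^p+\eta^p$ and $c=\xi+b\eta$.

\begin{Pro}
The surface $\Sigma=\{F=0\}\subset\Af^3_k$ is a non trivial form of $\Af^2_k$ with a rational point and trivial Picard group. There is a finite surjective morphism $\Af^2_k\to\Sigma$.
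\end{Pro}

\begin{proof}
The surface $\Sigma$ contains the origin, and $\Sigma_K=\Spec K[b,c_1]$ by \eqref{eq_geom}. By \eqref{eq_cover}, the finite cover of $\Sigma$ defined by $\eta^p=H$ is $\Spec k[\xi,\eta]$.

Let $I$ be an invertible ideal of $\mathcal{O}(\Sigma)$, and let $g$ generate it over $\kb$. The ideal $Ik[\xi,\eta]$ is principal. So after scaling, $g$ lies in $k[\xi,\eta]\cap\mathcal{O}(\Sigma_{\kb})=\mathcal{O}(\Sigma)$. Thus $\Pic(\Sigma)=0$.

To see that $\Sigma$ is non trivial, we show that it is not separably $\Af^1$-uniruled. Consider a dominant morphism $T\times\Af^1_k\to\Sigma$ which does not factor through $T$, with $T$ smooth and connected. In $\kappa(T)[\tau]$ we have
\[
a+b^{p+1}=t(ab)^p+c^p.
\]
The degrees $\alpha=\deg a$ and $\beta=\deg b$ are not both zero. By \eqref{eq_aniso}, $p(\alpha+\beta)\leq\max(\alpha,(p+1)\beta)$. So $p\alpha\leq\beta$, and in particular $\alpha<p\beta$. Let $\Delta$ be $\partial_\tau$ or a $k$-derivation of $\kappa(T)$. Then $\Delta a=-b^p\Delta b$, and comparing degrees gives $\Delta b=0$. So the nowhere vanishing form $db$ pulls back to zero, and the morphism is nowhere smooth.
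\end{proof}

\section{Contractible forms}\label{sec_contr}

\subsection{Dimension two}

The idea that $\Af^1$-connectedness forces the existence of many affine lines comes from \cite{CR}. We need a separable version, valid over any field.

\begin{Lem}\label{lem_conn}
Let $Y$ be a smooth, affine, geometrically integral $k$-variety of positive dimension. If $Y$ is $\Af^1$-connected, then it is separably $\Af^1$-uniruled.
\end{Lem}

\begin{proof}
For a smooth connected $k$-variety $T$, let $\mathcal{G}(T)$ consist of the morphisms $T\to Y$ which are smooth at some point, together with an extra element $*$. For a general smooth $T$, take the product over the connected components. Restriction is given by composition, a nowhere smooth composite being replaced by $*$. By the remark opening Subsection~\ref{sub_fam}, this defines a presheaf $\mathcal{G}$ and a morphism $Y\to\mathcal{G}$.

The presheaf $\mathcal{G}$ is a Nisnevich sheaf. Indeed, consider an \'etale cover of a connected $T$ by connected varieties. Any two members have a non empty fibre product over $T$. Moreover, being smooth at some point is unaffected by a dominant \'etale pull-back. So a compatible family of sections consists either only of $*$, or only of morphisms, and these glue.

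Suppose that $Y$ is not separably $\Af^1$-uniruled. Then $\mathcal{G}(T)\to\mathcal{G}(T\times\Af^1_k)$ is bijective for every $T$. So the sheaf of sets $\mathcal{G}$ is $\Af^1$-local, and $Y\to\mathcal{G}$ factors through $\pi_0^{\Af^1}(Y)$. But the two projections $Y\times Y\to Y$ are distinct elements of $\mathcal{G}(Y\times Y)$. Hence $\pi_0^{\Af^1}(Y)$ is not a point.
\end{proof}

We also use the following characterisation of the plane, due to T.~Fujita, M.~Miyanishi and T.~Sugie in characteristic zero, and to P.~Russell in general \cite{Rus2}. Over an algebraically closed field, a smooth connected affine surface with trivial Picard group, only constant units, and logarithmic Kodaira dimension $-\infty$ is an affine plane.

\begin{The}\label{th_contr}
\leavevmode
\begin{enumerate}[(i)]
\item Every $\Af^1$-connected form of $\Af^2_k$ is trivial.
\item Every $\Af^1$-contractible smooth affine surface over $k$ is isomorphic to $\Af^2_k$.
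\end{enumerate}
\end{The}

\begin{proof}
$(i)$ By Lemma~\ref{lem_conn} and Theorem~\ref{th_struct}, such a form $Y$ is a line bundle over a form $X$ of $\Af^1_k$. If $X$ is non trivial, then it is an $\Af^1$-invariant sheaf by Lemma~\ref{lem_curve}. The surjection $Y\to X$ then factors through $\pi_0^{\Af^1}(Y)=\Spec k$, which is absurd. So $X$ is trivial, and so is $Y$.

$(ii)$ Let $Y$ be such a surface. Then $Y_{\kb}$ is $\Af^1$-contractible \cite[\S1.2]{DMO}. So it is connected, its Picard group is trivial, and its units are constant \cite[\S4, Pro.~3.8]{MV}. By Lemma~\ref{lem_conn} it is separably $\Af^1$-uniruled.

Apply Lemma~\ref{lem_bracket} over $\kb$. Choose a locally closed smooth curve $T'\subset T$ which passes through a general point of $T$ and is tangent to $D$ there. Since the bracket is non zero, $T'\times\Af^1_{\kb}\to Y_{\kb}$ is generically \'etale. A non zero logarithmic pluricanonical form on $Y_{\kb}$ would pull back to one on $T'\times\Af^1_{\kb}$, which has none. So $Y_{\kb}$ has logarithmic Kodaira dimension $-\infty$, and $Y_{\kb}\cong\Af^2_{\kb}$. We conclude by $(i)$.
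\end{proof}

\begin{Cor}\label{cor_retract}
Every $k$-algebra retract of $k[x_1,\dots,x_N]$ of transcendence degree two is a polynomial ring. In particular, if $Y\times\Af^m_k\cong\Af^{m+2}_k$ for some $m$, then $Y\cong\Af^2_k$.
\end{Cor}

\begin{proof}
A retract of $\Af^N_k$ is affine, of finite type, formally smooth and $\Af^1$-contractible. So Theorem~\ref{th_contr}~$(ii)$ applies.
\end{proof}

\begin{Rem}
D.~Costa asked whether retracts of polynomial rings are polynomial rings, and proved it in transcendence degree at most one \cite{Cos}. Corollary~\ref{cor_retract} thus gives a positive answer in three variables. The case of characteristic zero is treated in \cite{Nag}, and partial results in characteristic $p$ are in \cite{KNS}. The cancellation statement was known over perfect fields \cite{Rus2}, and for $m=1$ over all fields \cite{BG}.
\end{Rem}

\subsection{Dimension at least four}

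We first recall a theorem of H.~Derksen, O.~Hadas and L.~Makar-Limanov. Let $A$ be a finitely generated subalgebra of a $\ZZ$-graded domain $\Lambda$ over a field. Write $\delta$ for the degree in $\Lambda$, and $g^+$ for the top homogeneous component of $g$. The graded ring ${\rm gr}\,A$ is the span of the $g^+$ for $g\in A$. The filtration of $A$ by $\delta$ is \emph{admissible} if $A$ has a finite set of generators such that every $g\in A$ is a linear combination of monomials in these generators of degree at most $\delta(g)$.

\begin{The}\label{th_dhm}{\rm\cite{DHM}, \cite[Th.~2.6]{Cra}}
If the filtration is admissible, then every non trivial $\Ga$-action on $A$ induces a non trivial $\Ga$-action on ${\rm gr}\,A$, for which $g^+$ is invariant whenever $g$ is invariant.
\end{The}

Recall also that for a $\Ga$-action on a domain, the factors of a non zero invariant are invariant.

Let $k$ be imperfect, and keep the notation $t,s,K,F,H$ of Subsection~\ref{pic_triv}. Let $d\geq4$ and $r=d-3$. We write $\mathbf{x}=(x_1,\dots,x_r)$ and $x=x_1\cdots x_r$. In $\Lambda=k[\mathbf{x},x^{-1},a,b,c]$, consider the subalgebra
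\[
A=k[\mathbf{x},a,b,c,y,z],\qquad\text{where }\ y=\frac{F}{x},\quad z=\frac{H-y^p}{x^2}.
\]

\begin{The}\label{th_stable}
The variety $Y=\Spec A$ satisfies
\[
Y_K\cong\Af^d_K,\qquad Y\times\Af^1_k\cong\Af^{d+1}_k,\qquad Y\not\cong\Af^d_k.
\]
\end{The}

\begin{proof}
\emph{Step 1: $Y_K\cong\Af^d_K$.}
By \eqref{eq_geom}, $a=xy+a_0$, where $a_0=c_1^p-b^{p+1}$. Put $y_1=y+sa_0$ and $b_1=b-y_1^p$. Then
\[
K[\mathbf{x},a,b,c,y]=K[\mathbf{x},y,b,c_1]=K[\mathbf{x},y_1,c_1][b_1]
\]
is a polynomial ring in $d$ variables. In this ring, $H-y^p=b-(y+sa)^p$ is congruent to $b_1$ modulo $x$. So $A_K$ is a polynomial ring, by Lemma~\ref{lem_modif}.

\emph{Step 2: $Y\times\Af^1_k\cong\Af^{d+1}_k$.}
Let $V$ be a new variable and put $\eta=y+xV$. This element is transcendental over $\Lambda$, so we may use \eqref{eq_cover}. Put
\[
z_1=h/x^2=z-x^{p-2}V^p.
\]
Then $A[V]$ is generated by $\mathbf{x},a,b,c,\eta,z_1$ and $V$. By \eqref{eq_cover}, this gives $A[V]=E[a_1][V]$, where $E=k[\mathbf{x},z_1,\xi,\eta]$ is a polynomial ring in $d$ variables and $a_1$ is transcendental over $E$. Moreover $b\in E[a_1]$, and
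\[
-x^2V=F-x\eta=a_1+x(xb^pz_1-\eta).
\]
So $A[V]$ is a polynomial ring, by Lemma~\ref{lem_modif}.

\emph{Step 3: a graded ring of $A$.}
We grade $\Lambda$ by $\delta(x_l)=-1$ and $\delta(a)=\delta(b)=\delta(c)=0$. Then $y$ is homogeneous of degree $r$, and $z^+=-y^p/x^2$ has degree $(p+2)r$. Let $P=k[\mathbf{x},a,b,c,\mathsf{y},\mathsf{z}]$ be a polynomial ring graded in the same way, and put
\[
A'=P/(x\mathsf{y}-F,\ x^2\mathsf{z}+\mathsf{y}^p).
\]
We have $A'[1/x]\cong\Lambda$, which has dimension $d$. The locus $x=0$ in $\Spec A'$ is given by $x=F=\mathsf{y}=0$, so it has dimension $d-1$. Thus $A'$ is a complete intersection of dimension $d$, and $x$ is a non zero divisor in it. So $A'$ is identified with $k[\mathbf{x},a,b,c,y,z^+]\subset\Lambda$.

The two equations of $A'$ are the top components of $x\mathsf{y}-F$ and $x^2\mathsf{z}+\mathsf{y}^p-H$, which vanish in $A$. Let $Q\in P$ represent a non zero $g\in A$. If $Q^+$ vanishes in $A'$, we can lower $\delta(Q)$ by subtracting a combination of these two relations. This process stops, since $\delta(Q)\geq\delta(g)$. At the end $\delta(Q)=\delta(g)$, and $g^+$ is the image of $Q^+$. Hence the filtration is admissible and ${\rm gr}\,A=A'$.

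\emph{Step 4: $Y\not\cong\Af^d_k$.}
Suppose that $A$ is a polynomial ring. As $\delta(y)>0$, one of its variables $g$ has $\delta(g)>0$. Translating another variable gives a non trivial $\Ga$-action which fixes $g$. By Theorem~\ref{th_dhm}, there is a non trivial $\Ga$-action on $A'$ which fixes $g^+$. Since $g^+$ is homogeneous of positive degree, it lies in the ideal $(y,z^+)$ of $A'$. Hence $F$ divides $g^+$ in $\Lambda$.

The scheme $\Spec A'_{\kb}$ is smooth where $x\neq0$. It is singular where $x=0$, because the differential of $x^2\mathsf{z}+\mathsf{y}^p$ vanishes there. So the open subset $x\neq0$ is stable under the action. On each orbit in this subset, $x_l$ gives a polynomial without zeros, hence a constant. So every $x_l$ is invariant.

The action therefore extends to a non trivial action on $L[a,b,c]$ over the field $L=k(\mathbf{x})$. It fixes $g^+$, and hence fixes $F$. We apply Theorem~\ref{th_dhm} to $L[a,b,c]$, where $a,b,c$ now have degrees $1,1,2$. As $2p>p+1$, the top component of $-F$ is $t(ab)^p+c^p$. We obtain a non trivial action on $L[a,b,c]$ which fixes this polynomial.

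Let $\psi:L[a,b,c]\to L[a,b,c][\tau]$ be its coaction. The element $t$ is not a $p$th power in $L(a,b,c)$. By \eqref{eq_aniso}, both $\psi(ab)$ and $\psi(c)$ have degree $0$ in $\tau$. So $a$, $b$ and $c$ are invariant, and the action is trivial. This contradiction ends the proof.
\end{proof}

\end{document}
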